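# The Stokes operator in convex and Lipschitz domains: resolvent estimates, $H^\infty$-calculus and maximal regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every bounded convex domain of $\mathbb R^d$, $d\ge2$, we prove that the no-slip Stokes operator satisfies the $L^p$ resolvent and gradient estimates and has a bounded $H^\infty$-calculus, for all $1<p<\infty$. In bounded Lipschitz domains of dimension two and three we obtain the $H^\infty$-calculus, and hence maximal regularity, in the optimal range of $p$. For Lipschitz domains with $d\ge4$ we raise the upper exponent in Shen's resolvent theorem from $2d/(d-1)$ to $2d/(d-3)$, and we reach the optimal lower exponent $3/2$ when $d\le9$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz domain. Let $L^p_\sigma$ be the space of fields in $L^p(\Omega;\mathbb C^d)$ whose extension by zero is divergence free in $\mathbb R^d$. Let $V=H^1_0\cap L^2_\sigma$, and let $\mathbb P$ be the orthogonal projection onto $L^2_\sigma$. For $0<\theta<\pi/2$ put $\Sigma_\theta=\{\lambda\ne0:|\arg\lambda|\le\pi-\theta\}$. For $\lambda\in\Sigma_\theta\cup\{0\}$ and $g\in H^{-1}$, let $u=\mathcal R_\lambda g\in V$ be the weak solution of
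$$\lambda u-\Delta u+\nabla\Pi=g,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0 .$$

On $L^2_\sigma$ we have $\mathcal R_\lambda=(\lambda+A)^{-1}$, where $A$ is the Stokes operator. We write $A_p$ for its part in $L^p_\sigma$ if $p\ge2$, and for its closure in $L^p_\sigma$ if $p<2$. Consider three properties.

* **(R)** $(1+|\lambda|)\|\mathcal R_\lambda f\|_p\le C_\theta\|f\|_p$ for all $\theta$, all $\lambda\in\Sigma_\theta\cup\{0\}$ and all $f\in L^2_\sigma\cap L^p$.
* **(H)** Property (R) holds, and $A_p$ has a bounded $H^\infty$-calculus on every sector $\{|\arg z|<\nu\}$, $0<\nu<\pi$.
* **(MR)** For $1<s<\infty$ and $f\in L^s(0,\infty;L^p_\sigma)$, the solution of $u'+A_pu=f$, $u(0)=0$, satisfies $\|u'\|_{L^sL^p}+\|A_pu\|_{L^sL^p}\le C\|f\|_{L^sL^p}$.

For $1<p<\infty$, (H) implies (MR) by the Dore–Venni theorem [DV].

### Previous results

Shen [S2] proved (R) for $d\ge3$ and $|1/p-1/2|<1/(2d)+\varepsilon$. Kunstmann and Weis [KW] proved (H) and (MR) in the same range. Gabel and Tolksdorf [GT] proved the corresponding results for $d=2$.

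Geng and Shen [GS3] extended (R) up to $p=\infty$ for $d=2$. Shen [S3] recently did the same for $d=3$, and deduced (R) for $1<p\le\infty$ in convex domains with $d\le3$. He also showed that (R) can fail in Lipschitz domains for $p<3/2$ if $d\ge3$, and for $p<4/3$ if $d=2$. He records that for $d\ge4$ the range of [S2] is still the best known, and that the sharp range is open. For earlier work on convex domains see [T1].

For $C^1$ domains, (R) holds for $1<p\le\infty$ [GS2, GS3], and Liang [L] recently proved (MR) for $1<p<\infty$.

### New results

**Theorem A.** Let $\Omega\subset\mathbb R^d$, $d\ge2$, be bounded and convex, and let $1<p<\infty$. Then (H) and (MR) hold. For all vector fields $f$ and matrix fields $F$ in $L^2\cap L^p$, and all $\lambda\in\Sigma_\theta\cup\{0\}$,
$$\|\nabla\mathcal R_0\operatorname{div}F\|_p\le C\|F\|_p,\tag{1.1}$$
$$(1+|\lambda|)\|\mathcal R_\lambda f\|_p+(1+|\lambda|)^{1/2}\|\nabla\mathcal R_\lambda f\|_p\le C\|f\|_p.\tag{1.2}$$
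Moreover, (R) holds for $p=\infty$.

**Theorem B.** Let $\Omega$ be a bounded Lipschitz domain. There is $\varepsilon>0$ such that (R), (H) and (MR) hold for
$$\begin{cases}\frac43-\varepsilon<p<\infty,&d=2,\\[2pt] \frac32-\varepsilon<p<\infty,&d=3,\\[2pt] \max\{\frac32,\frac{2d}{d+3}\}-\varepsilon<p<\frac{2d}{d-3}+\varepsilon,&d\ge4.\end{cases}$$

The table compares the finite exponents with the best earlier results known to me, omitting the $\varepsilon$'s.

| Domain | (R), previously | (H) and (MR), previously | All three, here |
|---|---|---|---|
| convex, $d\ge4$ | $[\frac{2d}{d+1},\frac{2d}{d-1}]$ | $[\frac{2d}{d+1},\frac{2d}{d-1}]$ | $(1,\infty)$ |
| convex, $d=3$ | $(1,\infty)$ | $[\frac32,3]$ | $(1,\infty)$ |
| Lipschitz, $d=2$ | $[\frac43,\infty)$ | $[\frac43,4]$ | $[\frac43,\infty)$ |
| Lipschitz, $d=3$ | $[\frac32,\infty)$ | $[\frac32,3]$ | $[\frac32,\infty)$ |
| Lipschitz, $d=4$ | $[\frac85,\frac83]$ | $[\frac85,\frac83]$ | $[\frac32,8]$ |

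By Shen's counterexamples, the ranges in Theorem B are optimal for $d=2,3$, and the lower endpoint is optimal for $d\le9$. I do not settle whether the remaining endpoints are optimal. The stationary estimate (1.1) is known for convex polyhedra in $\mathbb R^3$ [MaR]. I know no earlier proof of it for general convex domains with $d\ge3$.

Both theorems rest on a transfer principle. For $2\le q<\infty$, say that $\Omega$ satisfies $(S_q)$ if (1.1) holds with exponent $q$. By interpolation it then holds for all exponents in $[2,q]$.

**Theorem C.** Let $\Omega$ be a bounded Lipschitz domain satisfying $(S_q)$. Let $2\le p\le\infty$ and $1/p>1/q-1/d$. Then:

1. (R) holds, and $(1+|\lambda|)^{1/2}\|\mathcal R_\lambda\operatorname{div}F\|_p\le C\|F\|_p$.
2. If $p\le q$, then $(1+|\lambda|)^{1/2}\|\nabla\mathcal R_\lambda f\|_p\le C\|f\|_p$ for $f\in L^p_\sigma$.
3. If $p<\infty$, then (H) holds.

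Theorem C does not assume that $\mathbb P$ is bounded on $L^p$.

### Method and credits

The starting point is the work of Ri and Farwig [RF] on cylinders. They turn an exponential weight into a complex shift of the Fourier variable. The shifted problem on the cross-section remains solvable as long as the shift is limited by two eigenvalues: a Dirichlet eigenvalue, and a mean-zero eigenvalue that controls the pressure. They then obtain maximal regularity by extrapolating estimates that are uniform over a class of weights.

Section 3 applies the shift to a convex cone, which is a cylinder in the variable $\log|x|$. The two eigenvalue bounds there are $d-1$ and $2d$. Section 5 carries the weighted scheme to Lipschitz domains. As in the large-$\lambda$ analysis of [RF], the Neumann problem decides which weights are allowed.

Several other ideas are borrowed:

* The test field in Lemma 3.1 goes back to work on three-dimensional cones by Maz'ya–Plamenevskii and Kozlov–Maz'ya–Schwab [KMS].
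* Counting non-conical scales is familiar from [CN].
* Lemma 4.2 uses Savaré's translation method [Sa].
* Localizing at scale $N|\lambda|^{-1/2}$ and controlling the pressure by a Neumann problem follows [AGH, GS3].
* Nonlocal Caccioppoli inequalities for the Stokes resolvent in $\mathbb R^d$ are due to Tolksdorf [T2].

## 2. Conventions

By dilation, assume $\operatorname{diam}\Omega=1$. Constants in $\lesssim$ depend only on $\Omega$, $\theta$ and the exponents, unless stated otherwise. Vector fields on $\Omega$ are extended by zero. The Hardy–Littlewood maximal operator is $M$. Put
$$\delta(x)=\operatorname{dist}(x,\mathbb R^d\setminus\Omega),\qquad X^t=\{y\in\Omega:\operatorname{dist}(y,X)<t\},\qquad |u|_h=|\nabla u|+h^{-1}|u|,$$
$$\langle g\rangle_{q;z,r}=r^{-d/q}\|g\|_{L^q(\Omega\cap B(z,r))},\qquad \langle g\rangle_{z,r}=\langle g\rangle_{2;z,r}.$$
The letter $X$ always denotes a measurable subset of $\Omega$.

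We use the following standard facts about Lipschitz domains. See [Ga, Ch. III] for Bogovskii's theorem.

**(F1)** For $z\in\Omega$ and $r>0$ there is a domain $D(z,r)$ with $\Omega\cap B(z,r)\subset D(z,r)\subset\Omega\cap B(z,Cr)$ and the following properties. Poincaré's inequality holds on it with constant $Cr$. Every mean-zero $b\in L^2(D(z,r))$ is the divergence of some $\varphi\in H^1_0(D(z,r))$ with $\|\nabla\varphi\|_2\lesssim\|b\|_2$. On $\Omega$ itself, the last statement holds in every $L^s$, $1<s<\infty$. By duality, a mean-zero pressure is bounded by the negative norm of its gradient.

**(F2)** For $z\in\Omega$ and $r\le1$, the ball $B(z,r)$ contains a ball of radius $cr$ on which $\delta\ge cr$. Whenever $\delta(z)\le r$, the set $B(z,2r)\setminus\Omega$ contains a ball of radius $cr$. Also $|B(z,R)\cap\{0<\delta<t\}|\lesssim tR^{d-1}$, and $\|u/\delta\|_2\lesssim\|\nabla u\|_2$ on $H^1_0$.

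**(F3)** (De Giorgi–Nash, after flattening and reflection.) There is $\alpha\in(0,1/4]$ with the following property. Let $R\le1$, and let $\psi\in H^1(\Omega)$ be weakly harmonic in $\Omega\cap B(z,R)$ with zero Neumann data on $\partial\Omega\cap B(z,R)$. Then
$$\operatorname{osc}_{\Omega\cap B(z,s)}\psi\lesssim(s/R)^\alpha R^{1-d/2}\|\nabla\psi\|_2\qquad(s\le R/2).$$

By (F2) and Fubini's theorem,
$$\int_X|g|^q\lesssim\int_{X^r}\langle g\rangle_{q;y,r}^q\,dy\qquad(r\le1).\tag{2.1}$$

## 3. The stationary problem in convex domains

Let $O$ be an open convex set and $B$ a ball. A *solution in $(O,B)$* is a field $u\in H^1(B)$ that vanishes a.e. outside $O$ and satisfies $-\Delta u+\nabla\Pi=0$, $\operatorname{div}u=0$ in $O\cap B$, with $\Pi\in L^2$. Write $B_r=B(0,r)$.

**Lemma 3.1.** Let $\mathcal C\ne\mathbb R^d$ be an open convex cone with vertex $0$, and let $u$ be a solution in $(\mathcal C,B_1)$. Then $\int_{B_1}|\nabla u|^2|x|^{-\gamma}\,dx<\infty$ for every $\gamma<d$.

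*Proof.* Write $x=r\omega$ with $\omega\in S=S^{d-1}$. Let $H^1_{\mathcal C}$ be the space of functions in $H^1(S)$ that vanish a.e. outside $\mathcal C$. In this proof $\|\cdot\|$ is the $L^2(S)$ norm.

*Step 1: two eigenvalue bounds.* The set $\mathcal C\cap S$ lies in a hemisphere, whose first Dirichlet eigenvalue is $d-1$. Hence
$$\|\nabla_Sa\|^2\ge(d-1)\|a\|^2\qquad(a\in H^1_{\mathcal C}).\tag{3.1}$$
If $v\in H^1_{\mathcal C}$ has mean zero, then $v(\omega)+v(-\omega)$ is orthogonal to the spherical harmonics of degrees $0$ and $1$. The two summands live on disjoint sets, and the eigenvalue for degree $2$ is $2d$. Hence
$$\|\nabla_Sv\|^2\ge2d\|v\|^2.\tag{3.2}$$

*Step 2: the shifted problem on the cross-section.* Let $\mu=s+i\tau$ with $1-d<s<1$. Let $H$ be the Hilbert space of tangential fields $\xi\in H^1_{\mathcal C}$ with $\operatorname{div}_S\xi\in H^1_{\mathcal C}$. For tangential $\xi$,
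$$\operatorname{div}\big(r^\mu(\xi+v\omega)\big)=r^{\mu-1}\big((\mu+d-1)v+\operatorname{div}_S\xi\big).$$
So the fields $a\in H^1_{\mathcal C}$ for which $r^\mu a$ is solenoidal are exactly
$$a=J_\mu\xi:=\xi+v\omega,\qquad v=-\frac{\operatorname{div}_S\xi}{\mu+d-1},\qquad\xi\in H.$$
Note that $v$ has mean zero. Put $\mu^*=2-d-\mu$ and $\gamma=2s+d-2$, and define
$$\mathfrak b_\mu(a,c)=\int_S\nabla_Sa:\nabla_Sc-\mu(\mu+d-2)\,a\cdot c,\qquad\|a\|_\mu^2=\|\nabla_Sa\|^2+\tau^2\|a\|^2 .$$
For $a=J_\mu\xi$, the definition of $J_\mu$ gives
$$J_{\mu^*}\bar\xi=\bar a+\frac{\gamma}{1-\mu}\,\bar v\,\omega.\tag{3.3}$$

A solenoidal field $U$ satisfies $x\cdot\Delta U=\Delta(x\cdot U)$. Apply this to $U=r^\mu a$, for which $x\cdot U=r^{\mu+1}v$, and pair with $\bar v$ on $S$. The result is
$$\mathfrak b_\mu(a,\bar v\omega)=\|\nabla_Sv\|^2-(\mu+1)(\mu+d-1)\|v\|^2.$$
Since $(\mu+1)(\mu+d-1)=2d-(1-\mu)(\mu+d+1)$, we obtain
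$$\begin{aligned}\operatorname{Re}\mathfrak b_\mu(J_\mu\xi,J_{\mu^*}\bar\xi)={}&\|\nabla_Sa\|^2+\big(\tau^2-s(s+d-2)\big)\|a\|^2\\&+\gamma\Big[\frac{1-s}{|1-\mu|^2}\big(\|\nabla_Sv\|^2-2d\|v\|^2\big)+(s+d+1)\|v\|^2\Big].\end{aligned}$$

Let $s$ range over a compact subset of $(1-d,1)$. There $s(s+d-2)<d-1$, so by (3.1) the first line is at least $c\|a\|_\mu^2$. By (3.2) the bracket lies between $0$ and $C\|a\|_\mu^2$. Finally, $\gamma\ge0$ when $s\ge s_0:=1-d/2$. Thus for each $s_1\in(s_0,1)$ there are $\epsilon,c>0$ such that
$$\operatorname{Re}\mathfrak b_\mu(J_\mu\xi,J_{\mu^*}\bar\xi)\ge c\|J_\mu\xi\|_\mu^2\qquad(s_0-\epsilon\le s\le s_1).\tag{3.4}$$
In this strip, (3.3) also gives $\|J_{\mu^*}\bar\xi\|_\mu\le C\|J_\mu\xi\|_\mu$.

*Step 3: localization.* Take $\eta\in C_c^\infty(B_{3/4})$ with $\eta=1$ on $B_{1/2}$. The function $u\cdot\nabla\eta$ has mean zero. It vanishes outside a connected finite union of convex sets $\mathcal C\cap B(x_i,1/8)$ with $1/2\le|x_i|\le3/4$. Subtract from $\eta u$ a Bogovskii field on that union. This gives a solenoidal $\tilde u\in H^1_0(\mathcal C\cap B_1)$ equal to $u$ on $B_{1/4}$.

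Let $\varphi\in H^1_{\rm loc}(\mathbb R^d)$ be solenoidal and vanish outside $\mathcal C$. Take $\eta_0\in C_c^\infty(B_{1/4})$ equal to $1$ near $0$. Testing the equation with $\eta_0\varphi$ gives
$$\int\nabla\tilde u:\nabla\varphi=\int\nabla\tilde u:\nabla((1-\eta_0)\varphi)+\int\Pi\,\varphi\cdot\nabla\eta_0=\int F:\nabla\varphi+f\cdot\varphi,\tag{3.5}$$
where $F,f\in L^2$ do not depend on $\varphi$ and have compact support in $\mathbb R^d\setminus\{0\}$.

*Step 4: shifting the line.* Let $\hat u(\mu)=\int_0^\infty r^{-\mu}\tilde u(r\,\cdot)\,dr/r$. By (3.1), $\tilde u/r\in L^2$. So for $s_0-\epsilon\le s<s_0$ the integral converges in $H^1_{\mathcal C}$, the transform of $r\partial_r\tilde u$ is $\mu\hat u$, and $\hat u(\mu)\in J_\mu H$.

For these $\mu$ and $c\in J_{\mu^*}H$, the field $\varphi=r^{\mu^*}c$ is allowed in (3.5), because $\operatorname{Re}\mu^*>1-d/2$. We get
$$\mathfrak b_\mu(\hat u(\mu),c)=\ell_\mu(c):=\int F:\nabla(r^{\mu^*}c)+f\cdot r^{\mu^*}c\qquad(c\in J_{\mu^*}H).\tag{3.6}$$
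The functional $\ell_\mu$ is entire in $\mu$. By Plancherel's theorem in $\log r$, we have $|\ell_\mu(c)|\le\Psi(\mu)\|c\|_\mu$, where $\int\Psi(s+i\tau)^2d\tau$ is bounded for $s_0-\epsilon\le s\le s_1$.

By (3.4) and the Lax–Milgram lemma, problem (3.6) has a unique solution $a(\mu)\in J_\mu H$ throughout the strip. It is holomorphic in $\mu$, satisfies $\|a(\mu)\|_\mu\le C\Psi(\mu)$, and equals $\hat u(\mu)$ for $s<s_0$. The Paley–Wiener theorem for strips, applied to $(\nabla_Sa,\mu a)$, yields
$$\int|\nabla\tilde u|^2|x|^{-(2s+d-2)}dx=\int_0^\infty r^{-2s}\big(\|\nabla_S\tilde u\|^2+\|r\partial_r\tilde u\|^2\big)\frac{dr}r<\infty\qquad(s<s_1).$$
Since $s_1<1$ is arbitrary, the lemma follows. ∎

At each boundary point, a convex domain is nearly conical at all but boundedly many dyadic scales. This makes Lemma 3.1 uniform.

**Lemma 3.2.** Let $\Omega$ be convex and $0<\gamma<d$. Let $z\in\partial\Omega$, $R\le1$, and let $u$ be a solution in $(\Omega,B(z,R))$. Then $\mathcal E(r)=\int_{B(z,r)}|\nabla u|^2$ satisfies
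$$\mathcal E(r)\le C(\Omega,\gamma)\,(r/R)^\gamma\,\mathcal E(R)\qquad(r\le R).$$

*Proof.* By convexity, $\vartheta_z(r)=|\Omega\cap B(z,r)|/|B_r|$ is nonincreasing in $r$. For $r\le1$ its values lie in $[|\Omega|/|B_1|,1]$.

*Claim.* There is $n\in\mathbb N$, independent of $z,R,u$, with the following property. If $\vartheta_z(2^{-n}R)-\vartheta_z(R)\le1/n$, then $\mathcal E(2^{-k}R)\le2^{-k\gamma}\mathcal E(R)$ for some $k\in\{1,\dots,n\}$.

Suppose not. After rescaling we have convex sets $O_n=R_n^{-1}(\Omega-z_n)\cap B_1$ and solutions $u_n$ in $(O_n,B_1)$ with
$$\int_{B_1}|\nabla u_n|^2=1,\qquad\int_{B_{2^{-k}}}|\nabla u_n|^2>2^{-k\gamma}\quad(1\le k\le n).$$
The volumes $|O_n|$ are bounded below. By Blaschke's selection theorem, a subsequence converges in Hausdorff distance to a nonempty open convex set $O$. Then $1_{O_n}\to1_O$ a.e., each compact subset of $O$ eventually lies in $O_n$, and $0\in\partial O$.

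The ratio $|O\cap B_t|/|B_t|$ is constant for $0<t\le1$. So the open convex sets $tO\subset O\cap B_t$ have equal volume and coincide. Hence $O=\mathcal C\cap B_1$ for an open convex cone $\mathcal C\neq\mathbb R^d$.

Each $u_n$ vanishes on a half-ball, so $(u_n)$ is bounded in $H^1(B_1)$. For large $n$ the sets $O_n$ are star-shaped with respect to one fixed ball. Therefore the mean-zero pressures $\Pi_n$, extended by zero, are bounded in $L^2$. Along a subsequence, $u_n\to u$ weakly in $H^1$ and strongly in $L^2$, and $\Pi_n\rightharpoonup\Pi$. The limit is a solution in $(\mathcal C,B_1)$.

For real $\eta\in C_c^\infty(B_1)$,
$$\int\eta|\nabla u_n|^2=-\int\nabla u_n:(\bar u_n\otimes\nabla\eta)+\int\Pi_n\,\bar u_n\cdot\nabla\eta .$$
The right side converges to the same expression for $(u,\Pi)$, which equals $\int\eta|\nabla u|^2$. So $\nabla u_n\to\nabla u$ in $L^2_{\rm loc}(B_1)$, and $\int_{B_{2^{-k}}}|\nabla u|^2\ge2^{-k\gamma}$ for all $k\ge1$. By Lemma 3.1 this integral is $o(2^{-k\gamma})$. This contradiction proves the claim.

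Call $j\ge0$ *bad* if $\vartheta_z(2^{-j-n}R)-\vartheta_z(2^{-j}R)>1/n$. These differences sum to at most $n$, so there are at most $n^2$ bad indices. Put $e_j=2^{j\gamma}\mathcal E(2^{-j}R)$. If $j$ is not bad, then $e_{j+k}\le e_j$ for some $1\le k\le n$. In all cases $e_{j+1}\le2^\gamma e_j$. Hence $e_j\le2^{\gamma(n^2+n)}e_0$ for all $j$. ∎

**Proposition 3.3.** In a bounded convex domain, (1.1) holds for $1<p<\infty$.

*Proof.* The operator $TF=\nabla\mathcal R_0\operatorname{div}F$ is bounded and self-adjoint on $L^2$, so it suffices to treat $p>2$. We use Shen's criterion ([S1, Theorem 3.3]; see [S2] for vector fields). It states that $T$ is bounded on $L^p$ for $2<p<q$ provided that
$$\langle TF\rangle_{q;z,R}\lesssim\langle TF\rangle_{z,4R}\tag{3.7}$$
whenever $z\in\overline\Omega$, $R\le1/8$ and $F=0$ in $B(z,8R)$.

For such $F$, let $u=\mathcal R_0\operatorname{div}F$ and $x\in\Omega\cap B(z,R)$. The interior estimate gives $|\nabla u(x)|\lesssim\langle\nabla u\rangle_{x,\min(\delta(x),R)}$. If $\delta(x)<R$, apply Lemma 3.2 at a nearest boundary point, with radii $2\delta(x)$ and $2R$. In both cases
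$$|\nabla u(x)|\lesssim(1+R/\delta(x))^{(d-\gamma)/2}\langle\nabla u\rangle_{z,4R}.$$
Given $q<\infty$, choose $\gamma$ with $q(d-\gamma)<2$ and integrate using (F2). This gives (3.7). ∎

## 4. Test fields from the Neumann problem

From now on $\Omega$ is any bounded Lipschitz domain. Let $\mathcal H$ be the space of $G\in L^2(\Omega;\mathbb C^d)$ whose zero extension has divergence in $L^2(\mathbb R^d)$. For $G\in\mathcal H$ and $\psi\in H^1(\Omega)$ we have $\int G\cdot\nabla\psi=-\int\psi\operatorname{div}G$.

For $0<h\le1$ fix a partition of unity $\psi_i\in C_c^\infty(B(x_i,h))$ on $\Omega$, with $ch$-separated centres $x_i\in\Omega$ and $|\nabla\psi_i|\lesssim1/h$. Also fix the cut-off
$$\zeta=\min\{1,(\delta/h-1)_+\}.$$

**Lemma 4.1.** For $G\in\mathcal H$ there is $\mathcal B_hG\in H^1_0$ with $\operatorname{div}\mathcal B_hG=\operatorname{div}G$ such that, for every $X$,
$$\int_X|\mathcal B_hG|_h^2\lesssim\int_{X^{Ch}}\big(|\operatorname{div}G|^2+h^{-2}|G|^2\big).$$

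*Proof.* Each function $\operatorname{div}(\psi_iG)$ has mean zero on $D(x_i,h)$. Solve $\operatorname{div}\varphi_i=\operatorname{div}(\psi_iG)$ there by (F1), and note that $\|\varphi_i\|_2\lesssim h\|\nabla\varphi_i\|_2$. Put $\mathcal B_hG=\sum\varphi_i$. The supports have bounded overlap. ∎

In the rest of this section, $b\in L^2(\Omega)$ has mean zero. Let $E=\nabla\phi$, where $\Delta\phi=b$ with zero Neumann data. Thus $E\in\mathcal H$ and $\operatorname{div}E=b$. Put
$$\mathcal J(X,R)=\int_{X^R}\big(|E|^2+R^2|b|^2\big).$$

**Lemma 4.2.** For $0<R\le1$,
$$\int_{X\cap\{\delta<t\}}|E|^2\lesssim\frac tR\,\mathcal J(X,R)\quad(t>0),\qquad\int_{X\cap\{\delta\ge t\}}|\nabla E|^2\lesssim\frac{\mathcal J(X,R)}{tR}\quad(0<t\le R).$$

*Proof.* We may assume that $\phi$ is real. Cover $X$ by balls $B(z,\varrho)$ with $z\in X$ and $\varrho=\epsilon R$. For a small fixed $\epsilon$, we can arrange that the sets $D=D(z,2\varrho)$ lie in $X^R$ and have bounded overlap.

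It suffices to prove the first bound on one such ball, with $D$ in place of $X^R$. We may assume $t<c\varrho$ and $\delta(z)<2\varrho$, since otherwise the bound is trivial. Choose coordinates in which $\Omega\cap B(z,10\varrho)$ is the part of the ball above a Lipschitz graph.

Normalize $\phi$ to have mean zero on $D$. Take a standard cut-off $\eta\in C_c^\infty(B(z,2\varrho))$ equal to $1$ on $B(z,\varrho)$. For $0<\tau\le\varrho$ put $G=\eta E$ and $G_\tau=G(\cdot-\tau e_d)$. Both belong to $\mathcal H$, and they have the same $L^2$ norm.

On $\Omega$ we have $G=\nabla(\eta\phi)-\phi\nabla\eta$. Writing $\partial^\tau g=g(\cdot+\tau e_d)-g$, we obtain
$$\tfrac12\|G-G_\tau\|_2^2=\int(G-G_\tau)\cdot G=\int(\operatorname{div}G)\,\partial^\tau(\eta\phi)+\int G\cdot\partial^\tau(\phi\nabla\eta).$$
The vertical segments involved lie in $\Omega$. By Poincaré's inequality on $D$, the right side is at most
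$$\tau\|\operatorname{div}G\|_2\|\nabla(\eta\phi)\|_2+\tau\|G\|_2\|\nabla(\phi\nabla\eta)\|_2\lesssim\frac\tau\varrho\int_D\big(|E|^2+\varrho^2|b|^2\big).$$
Since $G_\tau=0$ where $\delta<c\tau$, the choice $\tau=t/c$ proves the first bound.

For the second bound, interior estimates on balls of radius comparable to $\min(\delta,R)$ give
$$\int_{X\cap\{\delta\ge t\}}|\nabla E|^2\lesssim\int_{X^{R/2}\cap\{\delta\ge t/2\}}\big((\delta^{-2}+R^{-2})|E|^2+|b|^2\big).$$
Apply the first bound to $(X^{R/2},R/2)$ on each layer $\delta\approx2^kt$, and sum over $k$. ∎

**Lemma 4.3.** There is $\varphi\in H^1_0$ with $\operatorname{div}\varphi=b$ such that $\Theta=|\nabla\varphi|+h^{-1}|\varphi-E|$ satisfies
$$\int_{X\cap\{\delta\ge t\}}\Theta^2\lesssim\frac{\mathcal J(X,R)}{(t+h)R}\qquad(N_0h\le R\le1,\ \ 0\le t\le R).$$
Here $N_0\ge1$ depends only on $\Omega$.

*Proof.* Put $G=(1-\zeta)E$ and $\varphi=\zeta E+\mathcal B_hG$. Then $\varphi\in H^1_0$ and $\operatorname{div}\varphi=b$. Moreover
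$$\Theta\lesssim1_{\{\delta\ge h\}}|\nabla E|+\Theta',\qquad\Theta'=h^{-1}1_{\{\delta<2h\}}|E|+|\mathcal B_hG|_h.$$
Lemma 4.2 bounds the first term. The function $\Theta'$ vanishes where $\delta>Ch$. By Lemmas 4.1 and 4.2,
$$\int_X\Theta'^2\lesssim\int_{X^{Ch}\cap\{\delta<2h\}}\big(h^{-2}|E|^2+|b|^2\big)\lesssim\frac{\mathcal J(X,R)}{hR}$$
as soon as $Ch\le R/2$. ∎

**Lemma 4.4.** Suppose that $b$ vanishes outside $B(z,2r)$, where $z\in\Omega$. Then $\|E\|_2\lesssim r\|b\|_2$. For $r\le R\le1$ and $\ell=\min\{\delta(z)+r,R\}$,
$$\|E\|_{L^2(\Omega\setminus B(z,R))}\lesssim r^{d/2}\|b\|_2\,R^{1-d/2}\,\frac r\ell\Big(\frac\ell R\Big)^\alpha.$$

*Proof.* The first bound follows from $\|E\|_2^2=-\int b\bar\phi$ and Poincaré's inequality on $D(z,2r)$. It implies the second when $R\le8r$.

Let $R>8r$. Take $g\in L^2$ with $\|g\|_2=1$ and $g=0$ in $B(z,R)$, and write $(I-\mathbb P)g=\nabla\psi$. Then
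$$\Big|\int E\cdot g\Big|=\Big|\int b\,\psi\Big|\lesssim r^{d/2}\|b\|_2\operatorname{osc}_{\Omega\cap B(z,2r)}\psi,$$
and (F3) applies to $\psi$. If $\ell<8r$, use (F3) with $s=2r$. If $\ell\ge8r$, then $\psi$ is harmonic in $B(z,\ell/2)\subset\Omega$. In that case $\operatorname{osc}_{B(z,2r)}\psi\lesssim(r/\ell)\operatorname{osc}_{B(z,\ell/2)}\psi$, and we use (F3) with $s=\ell/2$. ∎

## 5. A weighted resolvent estimate

### The weights

We use a maximal function that averages over boundary layers as well as balls:
$$\mathcal Mg(z)=\sup_{R>0,\ t\ge\delta(z)}\Big(\frac1{\min(t,R)\,R^{d-1}}\int_{\Omega\cap B(z,R)\cap\{\delta<t\}}|g|^2\Big)^{1/2}.$$
Taking $t$ large shows that $\langle g\rangle_{z,R}\le\mathcal Mg(z)$.

Call $w:\Omega\to(0,\infty]$ *$K$-admissible* if $\mathcal Mw\le Kw$ everywhere, where $K\ge1$. In that case $Kw\ge\|w\|_2$, so $w$ is bounded away from zero.

**Lemma 5.1.** Let $2<p\le\infty$. There is $K=K(p,\Omega)$ such that every nonzero $g\in L^p(\Omega)$ has a $K$-admissible majorant $w\ge|g|$ with $\|w\|_p\le2\|g\|_p$.

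*Proof.* We first show that $\mathcal M$ is bounded on $L^p$. Fix a small $r_*>0$ and split the supremum defining $(\mathcal Mg)^2$ into three parts.

* The part $t\ge R$ is bounded by $CM(|g|^2)$.
* If $t<R\le r_*$, the ball lies in one of finitely many boundary charts. Flattening the graph maps both $z$ and the region of integration into a box $\{|x'-z'|<R\}\times(0,Ct)$. So this part is bounded by a composition of the maximal operators in $x'$ and in $x_d$, applied to $|g|^2$.
* If $t<R$ and $R>r_*$, the average is at most $C\sup_{t\ge\delta(z)}t^{-1}\int_{\Omega\cap\{\delta<t\}}|g|^2$. Since $|\{0<\delta<t\}|\lesssim t$, this operator on $|g|^2$ is bounded on $L^\infty$ and of weak type $(1,1)$.

All three parts are therefore bounded on $L^{p/2}$. Following Rubio de Francia [Ru], put $K=2\max\{1,\|\mathcal M\|_{L^p\to L^p}\}$ and $w=\sum_{k\ge0}K^{-k}\mathcal M^k|g|$. ∎

Put $\rho_r=r/(r+\delta)$. The main estimate of this section holds in every Lipschitz domain and every dimension.

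**Theorem 5.2.** Let $\lambda\in\Sigma_\theta$, $h=|\lambda|^{-1/2}\le1$ and $0\le\beta\le1/4$. Let $w$ be $K$-admissible, let $F\in L^2$, and put $u=\mathcal R_\lambda\operatorname{div}F$. If $\langle F\rangle_{z,h}\le\rho_h(z)^\beta w(z)$ for all $z\in\Omega$, then
$$\langle|u|_h\rangle_{z,h}\le C(\Omega,\theta,K)\,\rho_h(z)^\beta w(z)\qquad\text{for all }z\in\Omega.$$

### Proof of Theorem 5.2

Write $U=|u|_h$. We work at a larger scale $r=Nh\le1$ with $N\ge N_0$. Until $N$ is fixed, constants do not depend on $N$ or $K$. Put
$$r_j=2^jr,\qquad\delta_j=\min\{\delta+r,r_j\},\qquad c_j=\frac r{\delta_j}\Big(\frac{\delta_j}{r_j}\Big)^\alpha,$$
$$\mathcal TW(z)=\sum_{j\ge0,\ r_j\le1}(1+j)^{1/2}c_j(z)\Big(r_j^{1-d}\int_{\Omega\cap B(z,4r_j)}\frac{|W|^2}{\delta_j}\Big)^{1/2}.$$
The term $j=0$ shows that $\langle W\rangle_{z,2r}\lesssim\mathcal TW(z)$.

**Lemma 5.3 (nonlocal Caccioppoli inequality).** For $z\in\Omega$,
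$$\langle U\rangle_{z,r}^2\lesssim\mathcal TU(z)\,\big(\mathcal TF(z)+N^{-1/2}\,\mathcal TU(z)\big).$$

*Proof.* Take $\chi\in C_c^\infty(B(z,2r))$ with $0\le\chi\le1$, $\chi=1$ on $B(z,r)$ and $|\nabla\chi|\lesssim1/r$. The function $b=\operatorname{div}(\chi u)=u\cdot\nabla\chi$ has mean zero, and
$$r^{-d/2}\|b\|_2\lesssim N^{-1}\mathcal TU(z).\tag{5.1}$$
Let $E,\varphi,\Theta$ be the objects of Section 4 for this $b$. Test the equation with $\chi u-\varphi\in V$. Since $E$ is a gradient, $\int u\cdot\bar E=0$. Therefore
$$\begin{aligned}\int\chi\big(\lambda|u|^2+|\nabla u|^2\big)={}&-\int\nabla u:(\bar u\otimes\nabla\chi)-\int F:\nabla(\chi\bar u)\\&+\lambda\int u\cdot\overline{(\varphi-E)}+\int(\nabla u+F):\nabla\bar\varphi.\end{aligned}$$
As $\lambda\in\Sigma_\theta$, this yields
$$\int_{B(z,r)}U^2\lesssim\int_{B(z,2r)}\big(N^{-1}U^2+|F|U\big)+\int_\Omega(U+|F|)\,\Theta.\tag{5.2}$$

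Split $\Omega$ into $X_0=\Omega\cap B(z,4r)$ and the sets $X_j=\Omega\cap B(z,4r_j)\setminus B(z,2r_j)$, where $j\ge1$ and $r_j\le1$. For $j\ge1$, the set $X_j^{r_j}$ misses $B(z,r_j)$, so $b$ vanishes on it. Lemma 4.4 therefore gives, for all $j\ge0$,
$$\mathcal J(X_j,r_j)\lesssim r^d\|b\|_2^2\,r_j^{2-d}c_j(z)^2.$$
Since $\delta_j\le r+\min(\delta,r_j)$, Lemma 4.3 gives
$$\begin{aligned}\int_{X_j}\Theta^2\delta_j&\le r\int_{X_j}\Theta^2+\int_0^{r_j}\!\!\int_{X_j\cap\{\delta\ge t\}}\Theta^2\,dx\,dt\\&\lesssim\big(N+\log(1+2^jN)\big)\frac{\mathcal J(X_j,r_j)}{r_j}\lesssim N(1+j)\,r^d\|b\|_2^2\,r_j^{1-d}c_j(z)^2.\end{aligned}$$
Apply the Cauchy–Schwarz inequality on each $X_j$ and use (5.1). For any $W$ we get
$$r^{-d}\int_\Omega|W|\,\Theta\lesssim N^{1/2}r^{-d/2}\|b\|_2\,\mathcal TW(z)\lesssim N^{-1/2}\,\mathcal TU(z)\,\mathcal TW(z).$$
Insert this in (5.2) with $W=U$ and $W=F$. ∎

**Lemma 5.4.** If $\langle W\rangle_{y,r}\le\rho_r(y)^\beta w(y)$ for all $y\in\Omega$, then $\mathcal TW\lesssim\rho_r^\beta\,\mathcal Mw$.

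*Proof.* Fix $z$ and write $\rho=\rho_r(z)$. The function $\delta_j$ changes by at most a factor $2$ over distances up to $r$. So, as in (2.1),
$$I_j:=r_j^{1-d}\int_{\Omega\cap B(z,4r_j)}\frac{|W|^2}{\delta_j}\lesssim r_j^{1-d}\int_{\Omega\cap B(z,5r_j)}\frac{\rho_r^{2\beta}w^2}{\delta_j}.$$

*Case $\delta(z)>10r_j$.* On $B(z,5r_j)$ we have $\delta_j=r_j$ and $\rho_r\approx\rho$. Also $c_j(z)=2^{-j}$. So the $j$-th term of $\mathcal TW(z)$ is at most $C(1+j)^{1/2}2^{-j}\rho^\beta\mathcal Mw(z)$.

*Case $\delta(z)\le10r_j$.* On $B(z,5r_j)$ we have $\delta_j\approx\delta+r$. In particular $c_j(z)\approx2^{-j\alpha}\rho^{1-\alpha}$. Put $t_0=\delta(z)+r=r/\rho$, and use $\rho_r\le1$.

The region $\{\delta<t_0\}$ contributes at most $C(t_0/r)\mathcal Mw(z)^2$ to $I_j$. Each layer $\{2^it_0\le\delta<2^{i+1}t_0\}$ contributes at most $C\mathcal Mw(z)^2$, and at most $j+4$ layers meet the ball. Hence $I_j\lesssim(1+j)\rho^{-1}\mathcal Mw(z)^2$. The $j$-th term is thus at most
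$$C(1+j)\,2^{-j\alpha}\rho^{1/2-\alpha}\mathcal Mw(z).$$

Since $1/2-\alpha\ge1/4\ge\beta$, summing over $j$ proves the lemma. ∎

We now finish the proof of Theorem 5.2. We have $\rho_h\le\rho_r$, and $\rho_r\approx\rho_r(z)$ on $B(z,2r)$. So (2.1) gives $\langle F\rangle_{z,r}\lesssim K\rho_r(z)^\beta w(z)$. The number
$$\Lambda=\sup_{z\in\Omega}\frac{\langle U\rangle_{z,r}}{\rho_r(z)^\beta w(z)}$$
is finite, because $U\in L^2$ and $\rho_r^\beta w$ is bounded below. Lemmas 5.3 and 5.4 give
$$\Lambda^2\le CK^3\Lambda+CK^2N^{-1/2}\Lambda^2.$$
Fix $N\ge N_0$ with $CK^2N^{-1/2}\le1/2$. Then $\Lambda\le2CK^3$. Since $\langle U\rangle_{z,h}\le N^{d/2}\langle U\rangle_{z,r}$ and $\rho_r\le N\rho_h$, the theorem follows when $Nh\le1$.

If $Nh>1$, then $\rho_h\ge1/(2N)$. The theorem then follows from the energy estimate and (2.1), which give $\|U\|_2\lesssim\|F\|_2\lesssim\|w\|_2\le Kw(z)$. ∎

## 6. Interior comparison and local regularity

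Let $\mathcal G_\lambda=(\lambda-\Delta)^{-1}$ on $\mathbb R^d$. The standard bounds on its kernel give
$$|\lambda|\,|\mathcal G_\lambda f|+|\lambda|^{1/2}|\nabla\mathcal G_\lambda f|\lesssim Mf\qquad(\lambda\in\Sigma_\theta).\tag{6.1}$$

**Proposition 6.1.** Let $2<p\le\infty$ and $0\ne f\in L^p_\sigma$. Let $w$ be the majorant of $(Mf)|_\Omega$ given by Lemma 5.1. For all $\lambda\in\Sigma_\theta$ with $h=|\lambda|^{-1/2}\le1$, and all $z\in\Omega$,
$$\langle|\mathcal R_\lambda f|_h\rangle_{z,s}\lesssim h\,w(z)\qquad(s\ge h),\tag{6.2}$$
$$|\lambda|\,|(\mathcal R_\lambda f-\mathcal G_\lambda f)(z)|\lesssim(h/\delta(z))^{1/4}\,w(z)\qquad(\delta(z)\ge h).\tag{6.3}$$

The weight $w$ does not depend on $\lambda$. This is what will allow us to integrate in $\lambda$.

*Proof.* Put $u=\mathcal R_\lambda f$ and $u^0=\mathcal G_\lambda f$. The field $u^0\in H^2(\mathbb R^d)$ is solenoidal, and $|u^0|_h\lesssim hw$ in $\Omega$ by (6.1). We correct its boundary values within a layer of width $Ch$.

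Let $W_{ij}=\partial_ju^0_i-\partial_iu^0_j$. Then $\operatorname{div}W=\Delta u^0=\lambda u^0-f$. Put $G=\lambda^{-1}\big((1-\zeta)f+W\nabla\zeta\big)$, so that
$$\zeta u^0+G=\lambda^{-1}\big(f+\operatorname{div}(\zeta W)\big).$$
The right side is solenoidal in $\mathbb R^d$, because $W$ is antisymmetric. Hence $G\in\mathcal H$ with $\operatorname{div}G=-u^0\cdot\nabla\zeta$, and
$$|\operatorname{div}G|+h^{-1}|G|\lesssim hw\,1_{\{\delta<2h\}}\quad\text{a.e.}$$

Define $k=\mathcal B_hG-(1-\zeta)u^0\in H^1(\Omega)$. Then $u^0+k\in V$, and $k$ vanishes where $\delta>Ch$. By Lemma 4.1, $\int_X|k|_h^2\lesssim h^2\int_{X^{Ch}}w^2$. The remainder $v=u-u^0-k$ belongs to $V$ and equals $\mathcal R_\lambda(\Delta k-\lambda k)$.

Next we write $-\lambda k$ as a divergence in $\Omega$. If $\psi_ik\ne0$, then by (F2) some ball $B(x_i,Ch)$ contains a ball of radius $ch$ outside $\Omega$. Add to $-\lambda\psi_ik1_\Omega$ a constant vector on that exterior ball, chosen so that the sum has mean zero. Solve the divergence equation in $B(x_i,Ch)$, row by row. This gives matrices $F_i$ supported in $B(x_i,Ch)$ with
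$$\operatorname{div}F_i=-\lambda\psi_ik\ \text{ in }\Omega,\qquad\|F_i\|_2\lesssim h^{-1}\|\psi_ik\|_2.$$

Thus $v=\mathcal R_\lambda\operatorname{div}F$ with $F=\nabla k+\sum_iF_i$, and
$$\langle F\rangle_{z,h}+\langle|k|_h\rangle_{z,h}\lesssim h\,\langle w\rangle_{z,Ch}\,1_{\{\delta(z)\le Ch\}}\lesssim h\,\rho_h(z)^{1/4}w(z).$$
Theorem 5.2 with $\beta=1/4$ now gives
$$\langle|u-u^0|_h\rangle_{z,h}\lesssim h\,\rho_h(z)^{1/4}w(z).\tag{6.4}$$
Together with $|u^0|_h\lesssim hw$, (2.1) and admissibility, this proves (6.2).

If $\delta(z)\ge h$, then $y=u-u^0$ solves the homogeneous resolvent system in $B(z,h)$. Its antisymmetric gradient $W'$ satisfies $(\lambda-\Delta)W'=0$, and $\Delta y=\operatorname{div}W'$. Interior estimates give $|y(z)|\lesssim h\langle|y|_h\rangle_{z,h}$. So (6.4) implies (6.3). ∎

The hypothesis $(S_q)$ enters only through the next lemma, and only at scale $h$.

**Lemma 6.2.** Assume $(S_q)$. There is $L\ge2$ with the following property. Let $0<h\le1$, and let $\lambda\in\Sigma_\theta\cup\{0\}$ satisfy $|\lambda|\le h^{-2}$. For $f,F\in L^q$ put
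$$u=\mathcal R_\lambda(f+\operatorname{div}F),\qquad\Phi=|F|+h|f|,\qquad Y(z)=\langle|u|_h\rangle_{z,Lh}+\langle\Phi\rangle_{q;z,Lh}.$$
If $2<p\le\infty$ and $1/p>1/q-1/d$, then
$$\langle|u|_h\rangle_{q;z,h}\lesssim Y(z),\qquad\langle u\rangle_{p;z,h}\lesssim hY(z).\tag{6.5}$$
If also $p<\infty$, there is $\kappa=\kappa(p,q,d)>0$ such that
$$\langle(h/\delta)^\kappa u\rangle_{p;z,h}\lesssim hY(z).\tag{6.6}$$

*Proof.* Choose $2=q_0<\dots<q_n=q$ with $1/q_i-1/q_{i+1}<1/d$. Normalize the pressure to have mean zero on $D(z,2^nh)$, and put $Z=|u|_h+|\Pi|$. By (F1) and the equation, $\langle Z\rangle_{z,2^nh}\lesssim Y(z)$ for a suitable $L$. We claim that, for $h\le t\le2^{n-1}h$,
$$\langle Z\rangle_{q_{i+1};z,t}\lesssim\langle Z\rangle_{q_i;z,2t}+\langle\Phi\rangle_{q;z,2t}=:Y'.\tag{6.7}$$

Write $s=q_{i+1}$. Take a standard cut-off $\eta\in C_c^\infty(B(z,2t))$ equal to $1$ on $B(z,t)$. In $\Omega$,
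$$-\Delta(\eta u)+\nabla(\eta\Pi)=\operatorname{div}(\eta F)+g,\qquad\operatorname{div}(\eta u)=u\cdot\nabla\eta,$$
where
$$g=\eta(f-\lambda u)-F\nabla\eta-2(\nabla u)\nabla\eta-u\Delta\eta+\Pi\nabla\eta.$$
Thus $|g|\lesssim h^{-1}(Z+\Phi)1_{B(z,2t)}$.

Write $g=\operatorname{div}F'$, where $F'$ is the gradient of the Newtonian potential of $g$. The exponent $s_*$ defined by $1/s_*=1/s+1/d$ satisfies $1<s_*<q_i$. The Hardy–Littlewood–Sobolev and Hölder inequalities give $\|F'\|_s\lesssim\|g\|_{s_*}\lesssim h^{d/s}Y'$. Sobolev's inequality on the ball gives $\|u\cdot\nabla\eta\|_s\lesssim h^{d/s}Y'$.

Subtract from $\eta u$ a Bogovskii field in $W^{1,s}_0(\Omega)$ and apply $(S_s)$. This gives $\|\nabla(\eta u)\|_s\lesssim h^{d/s}Y'$. By (F1), $\eta\Pi$ minus its mean over $\Omega$ obeys the same bound. That mean is $O(h^dY')$. This proves (6.7).

Iterating (6.7) gives the first bound in (6.5). The second follows by Sobolev's inequality on $B(z,h)$.

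For (6.6), choose $p_1>p$ with $1/p_1>1/q-1/d$, and define $\kappa$ by $1/p=\kappa/2+(1-\kappa)/p_1$. Hardy's inequality, applied after a cut-off, gives $\langle u/\delta\rangle_{z,h}\lesssim Y(z)$. Now apply Hölder's inequality to $(h|u|/\delta)^\kappa|u|^{1-\kappa}$, and use (6.5) with exponent $p_1$. ∎

## 7. Proofs of the main theorems

### Proof of Theorem C

The case $p=2$ follows from the energy estimate and the spectral theorem. Let $p>2$. By decreasing $q$, we may assume $q<p$ in parts 1 and 3, and $q=p$ in part 2.

**Parts 1 and 2.** Put $h=\min\{1,|\lambda|^{-1/2}\}$. Let $u=\mathcal R_\lambda f$ with $f\in L^p_\sigma$, and let $w$ be as in Proposition 6.1. Then
$$Y(z)\lesssim h\big(w(z)+\langle f\rangle_{q;z,Lh}\big).\tag{7.1}$$
For $|\lambda|\ge1$ this follows from (6.2). For $|\lambda|<1$ it follows from $\|u\|_{H^1}\lesssim\|f\|_2\lesssim w(z)$. Hence $\|Y\|_p\lesssim h\|f\|_p$.

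Now (6.5) and (2.1) give $\|u\|_p\lesssim h^2\|f\|_p$. For $p=\infty$, take the supremum in (6.5) instead. When $q=p$ they also give $\|\nabla u\|_p\lesssim h\|f\|_p$.

For $u=\mathcal R_\lambda\operatorname{div}F$, take an admissible majorant of $|F|$ and apply Theorem 5.2 with $\beta=0$, or the energy estimate if $|\lambda|<1$. This gives $\|Y\|_p\lesssim\|F\|_p$, and hence $\|u\|_p\lesssim h\|F\|_p$.

**Part 3.** By part 1, $A_p$ is invertible and sectorial of angle zero. It is densely defined because $L^p_\sigma$ is reflexive.

Let $m$ be holomorphic on $\{|\arg z|<\nu\}$, with $|m|\le1$ and with polynomial decay at $0$ and $\infty$. Choose $\theta<\min(\nu,\pi/2)$, and let $\Gamma=\partial\Sigma_\theta$, oriented upwards. It suffices to show that
$$2\pi i\,m(A)f=\int_\Gamma m(-\lambda)\,\mathcal R_\lambda f\,d\lambda$$
has $L^p$ norm at most $C\|f\|_p$, with $C$ independent of $m$. Define
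$$T_t=\int_{\Gamma\cap\{|\lambda|>t^{-2}\}}m(-\lambda)\,\mathcal G_\lambda\,d\lambda.$$
We split the contour at a place that depends on $x$. For a.e. $x\in\Omega$,
$$\begin{aligned}2\pi|m(A)f(x)|\le{}&\int_{|\lambda|\le1}|\mathcal R_\lambda f(x)|\,|d\lambda|+\int_{1<|\lambda|\le\delta(x)^{-2}}|\mathcal R_\lambda f(x)|\,|d\lambda|\\&+\int_{|\lambda|>\delta(x)^{-2}}|(\mathcal R_\lambda f-\mathcal G_\lambda f)(x)|\,|d\lambda|+\sup_{t>0}|T_tf(x)|\\=:{}&N_1(x)+N_2(x)+N_3(x)+N_4(x).\end{aligned}$$
On each ray of $\Gamma$ we use the parameter $h=|\lambda|^{-1/2}$, so that $|d\lambda|=2|\lambda|\,dh/h$.

*The terms $N_1$ and $N_3$.* Part 1 gives $\|N_1\|_p\lesssim\|f\|_p$. By (6.3),
$$N_3(x)\lesssim w(x)\int_0^{\delta(x)}\Big(\frac h{\delta(x)}\Big)^{1/4}\frac{dh}h\lesssim w(x).$$

*The term $N_2$.* Put $w_1=w+(M|f|^q)^{1/q}$. Since $q<p$, we have $\|w_1\|_p\lesssim\|f\|_p$. If $0<\delta(x)<h$, then by (F2) the set $B(x,h)\cap\{ch\le\delta\le2h\}$ has measure at least $c'h^d$. So Fubini's theorem, (6.6) and (7.1) give
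$$\int_{\Omega\cap\{\delta<h\}}\Big(\frac h\delta\Big)^{\kappa p}|\lambda\mathcal R_\lambda f|^p\lesssim\int_{\{ch\le\delta\le2h\}}\Big\langle\Big(\frac h\delta\Big)^\kappa\lambda\mathcal R_\lambda f\Big\rangle_{p;z,h}^p\,dz\lesssim\int_{\{ch\le\delta\le2h\}}w_1^p.$$
By Hölder's inequality in $h$, on each ray,
$$\Big(\int_{\delta(x)}^1|\lambda\mathcal R_\lambda f(x)|\frac{dh}h\Big)^p\lesssim\int_{\delta(x)}^1\Big(\frac h{\delta(x)}\Big)^{\kappa p}|\lambda\mathcal R_\lambda f(x)|^p\frac{dh}h.$$
Integrating in $x$, we get
$$\|N_2\|_p^p\lesssim\int_0^1\int_{\{ch\le\delta\le2h\}}w_1^p\,dz\,\frac{dh}h\lesssim\|w_1\|_p^p.$$

*The term $N_4$.* This is a maximal truncation in $\mathbb R^d$, and we use Cotlar's argument. The operator $T=2\pi i\,m(-\Delta)$ is bounded on $L^p(\mathbb R^d)$, uniformly in $m$, by Mikhlin's theorem. With $Q_t=(1-t^2\Delta)^{-1}$ we have the identities
$$T_t=(I-Q_t)T+T_tQ_t-(T-T_t)(I-Q_t),$$
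$$\mathcal G_\lambda Q_t=\lambda^{-1}Q_t+\lambda^{-1}t^{-2}\mathcal G_\lambda(Q_t-I),\qquad\mathcal G_\lambda(I-Q_t)=t^2(I-\lambda\mathcal G_\lambda)Q_t.$$
By Cauchy's theorem, $\int_{\Gamma\cap\{|\lambda|>t^{-2}\}}m(-\lambda)\,d\lambda/\lambda$ equals an integral over an arc of $|\lambda|=t^{-2}$. It is therefore bounded by $2\theta$.

Use the formula for $\mathcal G_\lambda Q_t$ where $|\lambda|>t^{-2}$, and the formula for $\mathcal G_\lambda(I-Q_t)$ where $|\lambda|\le t^{-2}$. With (6.1) this gives
$$N_4\lesssim M(Tf)+M(Mf)\quad\text{a.e.}$$

All four terms have $L^p$ norm at most $C\|f\|_p$, which proves (H). ∎

### Duality

Let $1<p<2$. Suppose that (H) holds for $p'$ and that $\mathbb P$ is bounded on $L^{p'}$. Then $L^p_\sigma$ is the dual of $L^{p'}_\sigma$. The adjoint of $A_{p'}$ inherits the resolvent bounds and the $H^\infty$-calculus. Its resolvent agrees with $\mathcal R_\lambda$ on the dense subspace $L^2_\sigma$, so this adjoint is the closure $A_p$ of $A$. Hence (H) holds for $p$.

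### Proof of Theorem A

Proposition 3.3 gives (1.1), and thus $(S_q)$ for every $q<\infty$. So Theorem C applies to every $2\le p\le\infty$. In a bounded convex domain, $\mathbb P$ is bounded on $L^p$ for all $1<p<\infty$ [GS1]. By duality, (H) holds for all these $p$.

Since $\mathcal R_\lambda f=\mathcal R_\lambda\mathbb Pf$, parts 1 and 2 of Theorem C give (1.2) for $p\ge2$. For $p<2$, the two terms in (1.2) are bounded by duality, using the $L^{p'}$ bounds for $\mathcal R_{\bar\lambda}\mathbb P$ and $\mathcal R_{\bar\lambda}\operatorname{div}$. ∎

### Proof of Theorem B

Every bounded Lipschitz domain satisfies $(S_q)$ for some $q>2d/(d-1)$. See [BS] for $d=3$, and [DM, MW] for the general case. For this $q$,
$$\frac1q-\frac1d<\frac{d-3}{2d}.$$
Theorem C therefore gives (H) for $2\le p<\infty$ if $d\le3$, and for $2\le p<2d/(d-3)+\varepsilon$ if $d\ge4$.

The projection $\mathbb P$ is bounded on $L^p$ for $3/2-\varepsilon<p<3+\varepsilon$ [FMM]. If $d=2$, it is bounded for $4/3-\varepsilon<p<4+\varepsilon$ [Mi]. The exponent conjugate to $2d/(d-3)$ is $2d/(d+3)$. Duality now gives the stated exponents below $2$. ∎

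**Remark.** In a bounded $C^1$ domain, $(S_q)$ holds for all $q$ [DM], and $\mathbb P$ is bounded on every $L^p$ with $1<p<\infty$ [FMM]. The same argument gives (H) for $1<p<\infty$, which strengthens the maximal regularity theorem of [L].
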